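\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Real canonical basis elements]{Real canonical basis elements, theta functions and positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The real elements of the canonical basis of the quantum virtual Grothendieck ring are shown to have nonnegative coefficients in every Dynkin type, as conjectured by Jang, Lee and Oh. More precisely, every real element is identified with a quantum theta function. The identification holds for Kazhdan--Lusztig type elements in any quantum cluster algebra which has a PBW system, a reddening sequence and a symmetrizer consisting of powers of one prime. The element is not assumed to be a cluster monomial.
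\end{abstract}
\maketitle

\section{Introduction}

In symmetric type, the positivity of canonical bases is explained by the purity of perverse sheaves \cite{Lu}. In non-symmetric type, dimensions of cohomology groups are replaced by traces of a diagram automorphism, and negative coefficients appear. It is natural to ask which part of the positivity survives.

The quantum virtual Grothendieck ring $\mathfrak K_q(\mathfrak g)$ of Kashiwara and Oh \cite{KO} is a good place to ask this question. It is a subring of a quantum torus, attached to a simple Lie algebra $\mathfrak g$. Jang, Lee and Oh \cite{JLO} constructed its canonical basis $\{L_q(m)\}$, which extends the dual canonical basis of the unipotent quantum coordinate algebra of $\mathfrak g$. An element $L_q(m)$ is called \emph{real} if $L_q(m)^k$ equals $L_q(m^k)$ up to a power of $q$ for all $k\geq1$. Conjecture 3 in \cite{JLO} asserts that every real element has coefficients in $\N[q^{\pm1/2}]$.

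For simply-laced $\mathfrak g$, this follows from Nakajima's work \cite{Na}. In the other types, Lee and Oh proved positivity for the fundamental polynomials and for truncated Kirillov--Reshetikhin polynomials in heart subrings; see \cite[Section 1]{Ja} for the present state of the problem. Jang \cite{Ja} has recently shown that the Kazhdan--Lusztig polynomials of $\mathfrak K_q(\mathfrak g)$ have negative coefficients in every non-simply-laced type, and that this can happen even for real elements.

In this paper, we prove the conjecture in all types (Theorem \ref{thm:main}). We deduce it from a general statement about quantum cluster algebras: a real element of a Kazhdan--Lusztig type basis is a quantum theta function (Theorem \ref{thm:real}). Positivity of cluster variables would not be enough for this purpose, because it is not known whether every real element is a cluster monomial.

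The proof has three steps. First, we show that the walls of the quantum scattering diagram are positive when the entries of the symmetrizer are powers of one prime. The strategy is that of \cite{GHKK, DMa}. The additional input is a Schur positivity statement, which we obtain from weights, together with a division argument known from rational $q$-Catalan numbers \cite{Ha}. Second, we compare the Kazhdan--Lusztig condition on the $k$-th power of a real element with its behavior as $k\to\infty$. This shows that the element is a single monomial in the part of the diagram which contains its leading exponent. Third, we pass from this monomial to the theta function by means of the valuative independence of Cheung, Magee, Mandel and Muller \cite{CMMM}.

We mention some related work. Quantum positivity in skew-symmetric type is due to Davison \cite{Da} for cluster monomials, and to Davison and Mandel \cite{DMa} for theta functions. In skew-symmetrizable type, Tang has treated cluster variables in rank three \cite{Ta1}, and greedy elements in rank two under the divisibility condition of \cite{LLRZ}; see \cite{Ta2}. In the second step we multiply by the inverse of the total wall-crossing element. A device of this kind is used by Gaiotto \cite{Ga} to characterize bar-invariant bases.

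The sections are arranged as follows. Section 2 constructs the scattering diagram and proves the positivity of its walls. Section 3 treats theta functions and their Newton polytopes. Section 4 identifies real elements with theta functions. Section 5 applies this to $\mathfrak K_q(\mathfrak g)$.

\section{The element $S$}

\subsection{Review of quantum seeds}\label{sec:seed}
We refer to \cite{BZ} for quantum cluster algebras. Let $M$ be a lattice of finite rank with a skew-symmetric form $\Lambda\colon M\times M\to\frac12\Z$. The quantum torus has a basis $\{X^m\}_{m\in M}$ over $\Z[v^{\pm1/2}]$, with
\[
X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}.
\]
The bar involution is the anti-involution which inverts $v^{1/2}$ and fixes every $X^m$.

We fix a seed. It consists of a basis $(f_i)_{i\in\tilde J}$ of $M$, a subset $J\subset\tilde J$, elements $b_j\in M$ and positive integers $d_j$ for $j\in J$, such that
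\begin{equation}\label{eq:compat}
\Lambda(f_i,b_j)=-\delta_{ij}d_j .
\end{equation}
The $X^{f_i}$ are the initial cluster variables, and the $b_j$ are the columns of the exchange matrix. \emph{Throughout the paper, all $d_j$ are powers of one fixed prime.}

The $b_j$ are linearly independent. Let $N=\bigoplus\Z b_j$ and $N^+=\bigoplus\N b_j$. The \emph{order} of $n=\sum n_jb_j$ is $|n|=\sum n_j$. We work with series $\sum_{n\in N^+}c_nX^{m+n}$, where $m\in M$ and $c_n\in\Q(v^{1/2})$. Such a series is \emph{pointed at $m$} if $c_0=1$. For instance, a cluster variable is pointed at its $g$-vector. To work \emph{modulo order $K$} means to discard the terms with $|n|>K$.

\subsection{Factorizations}
Let $G$ be the group of series pointed at $0$ with coefficients in $\Q(v)$. For $\theta\in M_\R$, let $G^\theta_+$, $G^\theta_0$ and $G^\theta_-$ be the subgroups of series whose nonzero exponents $n$ satisfy $\Lambda(\theta,n)>0$, $=0$ and $<0$, respectively. By induction on the order, every $P\in G$ factors uniquely as $P^\theta_+P^\theta_0P^\theta_-$. Modulo a given order, uniqueness gives
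\begin{equation}\label{eq:local}
P_+^{\theta+\varepsilon\eta}=P^\theta_+\,(P^\theta_0)^\eta_+,\qquad
P_0^{\theta+\varepsilon\eta}=(P^\theta_0)^\eta_0
\end{equation}
for $\eta\in M_\R$ and small $\varepsilon>0$.

For primitive $n\in N^+$, set $n^\perp=\{\theta\mid\Lambda(\theta,n)=0\}$. These hyperplanes are distinct. A point is \emph{general} if it lies on none of them, and \emph{general on $n^\perp$} if it lies on $n^\perp$ only. When we work modulo order $K$, only the hyperplanes with $|n|\le K$ are counted.

We set
\[
\Psi^+(u;z)=\prod_{k\ge0}(1+u^{2k}z),\qquad
\Psi^-(u;z)=\prod_{k\ge0}(1-u^{2k}z)^{-1}.
\]
These are power series in $z$ with coefficients in $\Q(u)$. The following lemma is the construction of Kontsevich and Soibelman \cite{KS}.

\begin{lem}\label{lem:S}
There is a unique $S\in G$ with the following property, modulo every order. If $n$ is primitive and $\theta$ is general on $n^\perp$ and close to $n$, then
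\[
S_0^\theta=\begin{cases}\Psi^+(v^{d_j};v^{d_j}X^{b_j})&\text{if } n=b_j,\\ 1&\text{otherwise.}\end{cases}
\]
Moreover, each of the factors $P=S^\theta_+,S^\theta_0,S^\theta_-$ satisfies $\overline P=P^{-1}$.
\end{lem}

\begin{proof}
Suppose that $\Lambda(n,n')=\Lambda(n,n'')=0$ and $n'+n''\in\N n$. Then $\Lambda(n',n'')=0$. Hence taking the part of $\log P$ supported on $\N n$ is a homomorphism on $G^n_0$. By \eqref{eq:local}, its value on $S_0^n$ is $\log S_0^\theta$. In particular, $S_0^\theta$ does not depend on the choice of $\theta$.

Adding a term $cX^{kn}$ to $S$ adds the same term to this series, modulo order $|kn|$, and does not affect the other rays. So $S$ exists and is unique, by induction on the order. Finally, $P\mapsto\overline P^{\,-1}$ is an automorphism of $G$ which preserves all factorizations and the prescribed series. It therefore fixes $S$ and its factors.
\end{proof}

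If $\theta$ is general on $n^\perp$, then $S_0^\theta$ is a series in $X^n$. We call it the \emph{wall function} at $\theta$.

\subsection{Two factors}
Let $x$ and $y$ be finite lists of central variables. If $h$ is a sum of monomials, we write $\Psi^\pm(u;hz)$ for the product of the $\Psi^\pm(u;\mu z)$ over the monomials $\mu$ of $h$, taken with multiplicity. Let $s_\lambda$ denote the Schur function. Fix an integer $w\ge1$, and consider the quantum torus with
\[
z^{(a,b)}z^{(a',b')}=u^{-w(ab'-a'b)}z^{(a+a',b+b')}.
\]

\begin{lem}\label{lem:schur}
Let $A=\Psi^{\pm}(u;s_1(x)z^{(1,0)})$ and $B=\Psi^{\pm}(u;s_1(y)z^{(0,1)})$, with independent signs. Then $AB=BDA$, where $D$ is a product of factors
\[
\Psi^\pm\big(u;u^js_\lambda(x)s_\mu(y)z^{(a,b)}\big),\qquad |\lambda|=a\ge1,\quad|\mu|=b\ge1,\quad j\in\Z .
\]
The factors are arranged by decreasing $b/a$, and there are finitely many of them for each $(a,b)$.
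\end{lem}

\begin{proof}
Consider the quiver with two vertices, one loop at each vertex, and $w$ arrows from one vertex to the other. Its semisimple representations of dimension $(a,b)$ are parametrized by $\Sigma_{a,b}=\Sym^a\mathbb A^1\times\Sym^b\mathbb A^1$. The union $\Sigma$ of these varieties is a commutative monoid.

The Grothendieck group of mixed Hodge modules on $\Sigma$, with $u=\mathbb L^{-1/2}$ adjoined and completed, is a $\lambda$-ring in which $-u$ is a line element. We write $\Exp$ for its plethystic exponential, and $*$ for the product twisted as in the torus above. Let $\mathsf X$ and $\mathsf Y$ be the classes of the constant sheaves on $\Sigma_{1,0}$ and $\Sigma_{0,1}$.

We use two published results. The first is the Harder--Narasimhan identity over $\Sigma$: for any stability condition, the normalized class of the stack of all representations is the ordered $*$-product of the classes of the semistable stacks \cite[Theorem B]{DMe}. The second applies when the Euler form is symmetric on each slope, as it is here. It states that the semistable class of a given slope is $\Exp\big(\frac{u}{1-u^2}\sum\mathrm{DT}_{a,b}\big)$; see \cite{MR} and \cite[Theorem A]{DMe}. Here $\mathrm{DT}_{a,b}$ is the class of the direct image to $\Sigma_{a,b}$ of the weight zero intersection complex of the moduli space of semistable representations. It is zero if there are no stable representations.

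For one of the two nontrivial stability conditions, all stable representations are one-dimensional. Comparing it with the other one, we obtain
\begin{equation}\label{eq:wc}
\Exp\Big(\frac{u^2\mathsf X}{1-u^2}\Big)*\Exp\Big(\frac{u^2\mathsf Y}{1-u^2}\Big)
=\prod_{b/a\text{ decreasing}}\Exp\Big(\frac{u\,\mathrm{DT}_{a,b}}{1-u^2}\Big).
\end{equation}
This identity determines the $\mathrm{DT}_{a,b}$ recursively. Therefore
\[
\mathrm{DT}_{a,b}=\sum_{|\lambda|=a,\ |\mu|=b}g_{\lambda\mu}(u)\,s_\lambda[\mathsf X]s_\mu[\mathsf Y],\qquad g_{\lambda\mu}\in\Q(u).
\]

The element $s_\lambda[\mathsf X]s_\mu[\mathsf Y]$ is the class of the $(\lambda,\mu)$-isotypic part of the direct image of the constant sheaf under the finite map $\mathbb A^{a+b}\to\Sigma_{a,b}$. This part is pure of weight zero and simple up to a shift. Different pairs $(\lambda,\mu)$ give different underlying perverse sheaves. Hence these classes are linearly independent, and \eqref{eq:wc} is an identity of symmetric functions in two alphabets.

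The moduli space is projective over $\Sigma_{a,b}$, so $\mathrm{DT}_{a,b}$ is the class of a pure complex of weight zero. In such a complex, a simple constituent of weight $i$ occurs only in cohomological degree $i$. Thus nothing cancels in the Grothendieck group, and $g_{\lambda\mu}\in\N[u^{\pm1}]$.

We now substitute $\mathsf X=u^{i}s_1(x)z^{(1,0)}$ and $\mathsf Y=u^{i'}s_1(y)z^{(0,1)}$, where $i,i'\in\{0,1\}$ and the variables are line elements. We have $s_\lambda[us_1(x)]=u^{|\lambda|}s_{\lambda'}(x)$. Also, $\Exp(u^jz/(1-u^2))$ equals $\Psi^+(u;u^jz)$ for odd $j$, and $\Psi^-(u;u^jz)$ for even $j$. The lemma follows after rescaling $z^{(1,0)}$ and $z^{(0,1)}$ by powers of $u$. The two extreme factors are $B$ and $A$, as one sees by setting one of these two variables to zero.
\end{proof}

\begin{lem}\label{lem:div}
Let $r\geq 1$, $s(t)=s_\lambda(1,t,\dots,t^{r-1})$ and $e=\gcd(|\lambda|,r)$. Then $h(t)=(1-t^e)s(t)/(1-t^r)$ belongs to $\N[t]$.
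\end{lem}

\begin{proof}
If $\zeta^r=1$, multiplication by $\zeta$ permutes the list $1,\zeta,\dots,\zeta^{r-1}$. So $s(\zeta)=\zeta^{|\lambda|}s(\zeta)$, and $s(\zeta)=0$ unless $\zeta^e=1$. Thus $h$ is a polynomial.

Up to a power of $t$, $s$ is a character of $SL_2$. Hence it is symmetric and unimodal about some center $c$. It follows that $(1-t^e)s$, and therefore $h$, has nonnegative coefficients in degrees at most $c$. Since $h$ is symmetric about $c-(r-e)/2\le c$, the lemma follows.
\end{proof}

\begin{defn}
An \emph{elementary factor} of class $n\in N^+\setminus\{0\}$ and degree $\delta$ is a series $\Psi^\pm(v^\delta;v^sX^n)$, where $s\in\Z$, $\delta$ is a power of the fixed prime, and $\Lambda(M,n)\subset\delta\Z$. A product of elementary factors is \emph{sorted} if $\Lambda(n,n')\ge0$ whenever a factor of class $n$ precedes one of class $n'$.
\end{defn}

\begin{prop}\label{prop:sort}
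Modulo any order, a finite product of elementary factors whose classes lie in a plane is equal to a sorted one with classes in the same plane.
\end{prop}

\begin{proof}
Let $A$ and $B$ be elementary factors of classes $n$ and $n'$, with $\Lambda(n,n')<0$. One of their degrees divides the other. Suppose that the degrees are $\delta$ and $r\delta$, respectively; the other case is symmetric.

Put $t=v^{2\delta}$ and $u=v^{r\delta}$. Since
\[
\Psi^\pm(v^\delta;z)=\Psi^\pm\big(u;(1+t+\dots+t^{r-1})z\big),
\]
Lemma \ref{lem:schur} applies with $x=(1,t,\dots,t^{r-1})$, $y=(1)$ and $w=-\Lambda(n,n')/(r\delta)$. By Lemma \ref{lem:div}, each factor of $D$ of class $an+bn'$ is a product of series $\Psi^\pm(v^{e\delta};v^sX^{an+bn'})$, where $e=\gcd(a,r)$. These are elementary, because $\Lambda(M,an+bn')\subset e\delta\Z$. Thus $AB=BDA$, where $D$ is a product of elementary factors of order at least $|n|+|n'|$.

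Now work modulo order $K$. Call two factors of a product, adjacent or not, an \emph{inversion} if their classes $n,n'$, read from left to right, satisfy $\Lambda(n,n')<0$. Let $I_k$ be the number of inversions with $|n|+|n'|=k$. On the nonzero points of $N^+$ in the plane, the relation $\Lambda(n,n')\ge0$ is a total preorder. So an unsorted product has an adjacent inversion, say of total order $k$. Applying the move above to it lowers $I_k$ by one and does not change $I_{k'}$ for $k'<k$. Hence $(I_2,\dots,I_{2K})$ decreases lexicographically, and the process stops.
\end{proof}

\subsection{Positivity of walls}

\begin{thm}\label{thm:wall}
Modulo any order, every wall function is a finite product of elementary factors.
\end{thm}

\begin{proof}
We use induction on the order $K$. Let $\theta$ be general on $n^\perp$. The ray $\theta+\R_{\ge0}n$ lies in $n^\perp$. Far along this ray, the wall function is the one prescribed in Lemma \ref{lem:S}, so the assertion holds there. After moving $\theta$ slightly, we may assume that the ray avoids all intersections of hyperplanes of codimension at least three.

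It suffices to pass one point $\theta_0$ at which the ray crosses another hyperplane. The series $S_0^{\theta_0}$ is supported on a plane containing $n$, and $\Lambda$ is nonzero on this plane. It factors uniquely as a product over the rays $\R_{\geq0}n'$ of the plane, either in the sorted order or in the reverse order. By \eqref{eq:local}, the factors are $S_0^{\theta_0-\varepsilon n'}$ in the first case and $S_0^{\theta_0+\varepsilon n'}$ in the second.

Assume the assertion for $S_0^{\theta_0+\varepsilon n}$. By induction, the other $S_0^{\theta_0+\varepsilon n'}$ are products of elementary factors, up to terms of order $K$. Those terms are central modulo order $K$, so they do not affect the sorted factor on the ray of $n$. Proposition \ref{prop:sort} now gives the assertion for $S_0^{\theta_0-\varepsilon n}$.
\end{proof}

Let $Z=\Psi^+(v^\delta;v^sX^n)$ be elementary, and let $\Lambda(m,n)=\epsilon a\delta$ with $a>0$ and $\epsilon=\pm1$. Then $Z^\epsilon X^mZ^{-\epsilon}$ is $X^m$ times a product of $a$ factors $1+v^iX^n$. For $\Psi^-$, the factors are $(1-v^iX^n)^{-1}$.

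Consequently, if $Z$ is the wall function at a point $x$ general on $n^\perp$, and $\Lambda(m,n)$ is nonzero with sign $\epsilon$, then
\begin{equation}\label{eq:bend}
Z^\epsilon X^mZ^{-\epsilon}=\sum_{j\ge0}\kappa_x(m,j)X^{m+jn},\qquad\kappa_x(m,j)\in\N[v^{\pm1}].
\end{equation}
Write $\Lambda(M,n)=a_n\Z$ with $a_n>0$. There is a series $\phi_x\in1+z\N[[z]]$ such that, at $v=1$,
\begin{equation}\label{eq:classical}
\sum_j\kappa_x(m,j)z^j=\phi_x(z)^{|\Lambda(m,n)|/a_n}.
\end{equation}

\begin{ex}
The hypothesis on the $d_j$ cannot simply be dropped. Take $J=\{1,2\}$, $d_1=2$, $d_2=3$ and $\Lambda(b_1,b_2)=-6$. On the wall through $-(b_1+b_2)$, an exponent $m$ with $\Lambda(m,b_1+b_2)=1$ has $\kappa_x(m,1)=v^2-1+v^{-2}$. Compare \cite{LLRZ}.
\end{ex}

\section{Theta functions}

\subsection{Broken lines}
For a series $f$ and $\theta\in M_\R$, we set
\[
f_\theta=(S^\theta_+)^{-1}fS^\theta_+ .
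\]
Let $C^\pm$ be the open cone on which $\pm\Lambda(\theta,b_j)>0$ for all $j$. Then $f_\theta=f$ on $C^-$, and $f_\theta=S^{-1}fS$ on $C^+$.

By \eqref{eq:local}, crossing $n^\perp$ from its positive side to its negative side replaces $f_\theta$ by $Zf_\theta Z^{-1}$, where $Z$ is the wall function. So the map $f\mapsto f_\theta$ preserves series with coefficients in $\Z[v^{\pm1/2}]$. By Lemma \ref{lem:S}, it commutes with the bar involution.

Let $\gamma_m(f)$ be the coefficient of $X^m$ in $f_m$. It is also the coefficient of $X^m$ in $f_\theta$ for any $\theta$ sufficiently close to $m$. Indeed, $f_\theta$ and $f_m$ are conjugate by an element of $G^m_0$. Such an element commutes with $X^m$, and the constant term is a trace on the quantum torus.

By triangularity, there is a unique series $\vartheta_m$ pointed at $m$ with $\gamma_{m'}(\vartheta_m)=\delta_{mm'}$ for all $m'$. It is the \emph{theta function} of $m$. We have $f=\sum_m\gamma_m(f)\vartheta_m$. We also set
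\[
\tau_m=S^m_+X^m(S^m_+)^{-1}.
\]
In general, $\tau_m$ is different from $\vartheta_m$.

A \emph{broken line} for $m$ is a continuous path $(-\infty,0]\to M_\R$ with finitely many linear pieces, of velocities $-m_0,\dots,-m_s$, where $m_0=m$. Its $i$-th bend is at a point $x_i$ general on some $n_i^\perp$, which it crosses transversally. We require $m_i=m_{i-1}+j_in_i$, with $j_i>0$ and $\kappa_{x_i}(m_{i-1},j_i)\ne0$. Its monomial is $\prod_i\kappa_{x_i}(m_{i-1},j_i)X^{m_s}$.

Outside a countable union of hyperplanes, a point $\theta$ has the property that no broken line ending at $\theta$ meets two hyperplanes at the same point. We call such a point \emph{very general}. The first assertion below is a form of the consistency lemma of \cite{CPS}; see also \cite{DMa}.

\begin{prop}\label{prop:theta}
For very general $\theta$, the series $(\vartheta_m)_\theta$ is the sum of the monomials of the broken lines for $m$ ending at $\theta$. In particular:
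\begin{itemize}
\item[(a)] for general $\theta$, the coefficients of $(\vartheta_m)_\theta$ lie in $\N[v^{\pm1}]$;
\item[(b)] $\gamma_{m''}(\vartheta_m\vartheta_{m'})\in\N[v^{\pm1/2}]$ for all $m,m',m''$.
\end{itemize}
\end{prop}

\begin{proof}
Let $c_\theta(m')$ be the coefficient of $X^{m'}$ in $(\vartheta_m)_\theta$, and work modulo order $|m'-m|$. Move $\theta$ to infinity in the direction $m'$. Suppose that it crosses $n^\perp$ at $x$, passing from $\theta'$ to $\theta''$. By \eqref{eq:bend},
\[
c_{\theta'}(m')=c_{\theta''}(m')+\sum_{j>0}\kappa_x(m'-jn,j)\,c_{\theta''}(m'-jn).
\]
At infinity the coefficient is $\gamma_{m'}(\vartheta_m)=\delta_{mm'}$. Induction on $|m'-m|$ gives the first assertion, and hence (a). To obtain (b), apply (a) at a general point close to $m''$.
\end{proof}

\subsection{Cluster variables}
For a seed $t$ obtained by mutation, let $C_t$ be the interior of the cone spanned by the $g$-vectors of its mutable variables and by the $\pm f_i$, $i\notin J$. The initial seed has the cone $C^-$.

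\begin{prop}\label{prop:cluster}
Let $U$ be a quantum cluster monomial of $t$, with $g$-vector $g$. Then $U_\theta=X^g$ for $\theta\in C_t$, and $U=\tau_g=\vartheta_g$. Hence, for $f$ in the quantum cluster algebra and $\theta\in C_t$, the series $f_\theta$ is the Laurent expansion of $f$ in the seed $t$, written in terms of $g$-vectors.
\end{prop}

\begin{proof}
At $v=1$, our walls form a consistent scattering diagram whose only incoming walls are the $b_j^\perp$, with functions $1+X^{b_j}$. By uniqueness, this is the cluster scattering diagram of \cite{GHKK}. We use three of its properties \cite[Theorems 1.24, 2.13 and Corollary 3.9]{GHKK}.
\begin{itemize}
\item No nontrivial wall meets $C_t$.
\item The facet between $C_t$ and $C_{\mu_kt}$ lies in $c^\perp$, where $c$ is the $k$-th $c$-vector made positive. There $a_c=d_k$ and $\phi_x=1+z$.
\item The classical theta function of $g\in\overline{C_t}\cap M$ is the monomial $X^g$ in the chamber $C_t$.
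\end{itemize}

By Theorem \ref{thm:wall}, elementary factors cannot cancel at $v=1$. So the wall functions are trivial inside $C_t$. On the facet, the wall function is a single factor $Z=\Psi^+(v^{d_k};v^sX^c)$, and $\overline Z=Z^{-1}$ forces $s=d_k$.

Quantum mutation is the composite of the monomial change given by the $g$-vectors and conjugation by this series $Z$ or its inverse \cite{FG,Ke}. Explicitly, crossing the facet sends the monomial of the new $g$-vector $g'$ to the exchange binomial $X^{g'}+X^{g'+c}$, and it fixes the other cluster variables. Induction on the number of mutations gives $U_\theta=X^g$.

Since $g\in\overline{C_t}$, formula \eqref{eq:local} gives $U=\tau_g$. Finally, $(\vartheta_g)_\theta$ has nonnegative coefficients and specializes to $X^g$ at $v=1$. So it equals $X^g$, and $\vartheta_g=U$.
\end{proof}

\emph{From now on we assume that the seed has a reddening sequence}, that is, $C^+=C_t$ for some $t$.

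Call $m$ \emph{finite} if both $\vartheta_m$ and $S^{-1}\vartheta_mS$ are Laurent polynomials. Let $\mathcal R$ be the $\Z[v^{\pm1/2}]$-span of the $\vartheta_m$ with $m$ finite.

\begin{lem}\label{lem:R}
$\mathcal R$ is a ring, and it contains all cluster variables.
\end{lem}

\begin{proof}
Let $m$ and $m'$ be finite. By Proposition \ref{prop:theta}, a theta function $\vartheta_{m''}$ occurring in $\vartheta_m\vartheta_{m'}$ has its support inside the support of this product, both on $C^-$ and on $C^+$. So $m''$ is finite, and only finitely many $m''$ occur. The second assertion follows from Proposition \ref{prop:cluster} and the Laurent phenomenon.
\end{proof}

\subsection{Newton polytopes}
The next proposition and its proof are a special case of the valuative independence of \cite{CMMM}. We include the argument, since we need it on both chambers.

\begin{prop}\label{prop:VI}
Let $f\in\mathcal R$ and $\gamma_m(f)\ne0$. For $\theta\in C^-\cup C^+$, the Newton polytope of $(\vartheta_m)_\theta$ is contained in that of $f_\theta$.
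\end{prop}

\begin{proof}
We may take $\theta$ very general. Let $\ell\colon M\to\R$ be linear and injective. Such functions are dense. So it suffices to show that, for distinct finite $m$, the exponents which minimize $\ell$ on $(\vartheta_m)_\theta$ are distinct. By positivity, we may put $v=1$. Write $\nu(m)$ for the minimum of $\ell$. Proposition \ref{prop:theta} shows that $\vartheta_m^k-\vartheta_{km}$ has nonnegative coefficients at $\theta$. Hence
\begin{equation}\label{eq:val}
\nu(km)\ge k\nu(m).
\end{equation}

Let $\Gamma$ be a broken line for $m$ whose final exponent attains $\nu(m)$. Suppose that $\Gamma$ crosses $n^\perp$ at $x$, with or without bending. If the exponent changes there from $m'$ to $m'+jn$, put $t_x=j/|\Lambda(m',n)|$. By \eqref{eq:classical},
\[
0\le t_x\le D_x:=\deg\phi_x/a_n\le\infty .
\]
Conversely, every rational $t\in[0,D_x]$ is realized by an exponent whose pairing with $n$ is sufficiently divisible. Indeed, if $\phi_x$ contains $z^{j_0}$ with $j_0\geq ta_n$, then $\phi_x^k$ contains $z^{kta_n}$ for sufficiently divisible $k$. This uses only one coefficient of $\phi_x$, so it remains true near $x$ in $n^\perp$.

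Near $m'$, the map $m'\mapsto m'+t_x|\Lambda(m',n)|n$ agrees with an invertible rational linear map. Let $\ell_x$ be the composite of $\ell$ with these maps for all bends after $x$. Then $\ell_x(n)\ne0$. We claim that
\begin{equation}\label{eq:taut}
t_x=0\ \text{ if }\ell_x(n)>0,\qquad t_x=D_x\ \text{ if }\ell_x(n)<0 .
\end{equation}

If not, change $t_x$ by a small rational number, within $[0,D_x]$ and with sign opposite to that of $\ell_x(n)$. Keep the numbers $t_{x'}$ at the other bends. We obtain a path close to $\Gamma$, with rational exponents and initial exponent $m$. Its final exponent has a smaller value of $\ell$. It ends in the same open chamber, and after moving it slightly we may assume that its endpoint is very general. Multiplying all exponents by a sufficiently divisible $k$ turns it into a broken line for $km$. This contradicts \eqref{eq:val}.

Now \eqref{eq:taut} determines $\Gamma$ backwards from $\theta$ and its final exponent. In particular, the final exponent determines $m$.
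\end{proof}

\section{Real elements}

\subsection{Standard elements}

\begin{defn}
A \emph{PBW system} is a sequence $F_1,\dots,F_\rho$ of cluster variables, frozen ones allowed, whose $g$-vectors $g_1,\dots,g_\rho$ form a basis of $M$, together with subsets $J\supset J_1\supset\dots\supset J_\rho$ such that, for each $l$:
\begin{itemize}
\item[(a)] all exponents of $F_l$ lie in $g_l+\sum_{j\in J_l}\N b_j$;
\item[(b)] $\Lambda(g_l,b_j)\ge0$ for all $j\in J_l$.
\end{itemize}
\end{defn}

We fix a PBW system. For $m=\sum m_lg_l\in M$, let $E(m)$ be the series $F_1^{m_1}\cdots F_\rho^{m_\rho}$, multiplied by the power of $v^{1/2}$ which makes it pointed at $m$. Negative exponents $m_l$ are allowed. We call $m$ \emph{dominant} if all $m_l\ge0$. In that case $E(m)\in\mathcal R$, by Lemma \ref{lem:R}.

Every series pointed at $m$ has a unique expansion in the $E(m+n)$, $n\in N^+$. Limits below are taken $v$-adically in $\Q((v^{1/2}))$.

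\begin{lem}\label{lem:conv}
Let $g$ be dominant, and write $\tau_{kg}=\sum_{n\in N^+}\beta_n(k)E(kg+n)$. Then, for each $n$, the sequence $\beta_n(k)$ converges as $k\to\infty$.
\end{lem}

\begin{proof}
Setting $X^{b_j}=0$ for $j\notin J_l$ defines an endomorphism $\pi_l$ of $G$, which preserves all the subgroups $G^\theta_+,G^\theta_0,G^\theta_-$. Put $A_l=\pi_l(S)$, $A_0=S$ and $A_{\rho+1}=1$.

Let $P_l=S_+^{g_l}$. By Proposition \ref{prop:cluster}, $F_l=P_lX^{g_l}P_l^{-1}$. By (a), the same formula holds with $\pi_l(P_l)$ in place of $P_l$. So $\pi_l(P_l)^{-1}P_l$ lies in $G_+^{g_l}$ and commutes with $X^{g_l}$. Hence it equals $1$, and $\pi_i(P_l)=P_l$ for $1\le i\le l$.

It follows that, for $0\le i\le l$, the series $P_l^{-1}A_i$ is supported on $\Lambda(g_l,\cdot)\le0$. For $i=l$, it is supported on $\Lambda(g_l,\cdot)=0$, by (b). Therefore $F_l=A_lX^{g_l}A_l^{-1}$.

Put $U_i=A_{i-1}^{-1}A_i$. By what we have just seen, $U_i$ is supported on $\Lambda(g_l,\cdot)\le0$ if $i\le l$. By (b), it is supported on $\Lambda(g_l,\cdot)\ge0$ if $i>l$. We have
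\[
S^{-1}F_1^{m_1}\cdots F_\rho^{m_\rho}=U_1X^{m_1g_1}U_2\cdots U_\rho X^{m_\rho g_\rho}U_{\rho+1}.
\]
Thus the coefficient of $X^{m+n}$ in $S^{-1}E(m)$ is a finite sum, over the decompositions $n=n_1+\dots+n_{\rho+1}$, of terms
\[
c\,v^{\sum_lm_le_l},\qquad e_l=\sum_{i>l}\Lambda(g_l,n_i)-\sum_{i\le l}\Lambda(g_l,n_i)\ge0,
\]
with $c\in\Q(v)$ independent of $m$. Take $m=kg+n'$, with $n'$ fixed. Since $g$ is dominant, each term converges as $k\to\infty$.

In the same way, the coefficient of $X^{kg+n}$ in
\[
S^{-1}\tau_{kg}=(S_0^gS_-^g)^{-1}X^{kg}(S^g_+)^{-1}
\]
converges. After multiplication by $S^{-1}$, the equation defining the $\beta_n(k)$ becomes a unitriangular linear system whose entries and right-hand sides converge. The lemma follows by induction on $|n|$.
\end{proof}

\subsection{Identification with theta functions}

\begin{thm}\label{thm:real}
Let $g$ be dominant, and let $L\in\mathcal R$ be bar-invariant. Suppose that, for all $k\ge1$,
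\begin{equation}\label{eq:KL}
L^k=E(kg)+\sum_{0\ne n\in N^+}\alpha_n(k)E(kg+n),\qquad\alpha_n(k)\in v\Z[v].
\end{equation}
Then $L=\tau_g=\vartheta_g$. In particular, $L$ has coefficients in $\N[v^{\pm1}]$ in every seed.
\end{thm}

\begin{proof}
We first show that $L=\tau_g$. Write
\[
L_g=X^g+\sum_{n\ne0}c_nX^{g+n}.
\]
The $c_n$ are bar-invariant Laurent polynomials. Suppose that some $c_n$ is nonzero, and choose such an $n$ with $|n|$ minimal. Put $a=\Lambda(g,n)$ and $[k]_a=\sum_{i=0}^{k-1}v^{a(2i-k+1)}$.

The series $(L_g)^k-X^{kg}$ has no terms of order less than $|n|$, and its coefficient at $X^{kg+n}$ is $c_n[k]_a$. Conjugation by $S^g_+$ does not change the terms of lowest order. So the same statements hold for $L^k-\tau_{kg}$. Hence
\[
\beta_n(k)+c_n[k]_a=\alpha_n(k)\in v\Z[v].
\]

Let $cv^{-h}$ be the lowest term of $c_n$. Bar invariance gives $h\ge0$. If $a\ne0$, then for $k\geq2$ the lowest exponent in $\beta_n(k)$ is $-h-(k-1)|a|$. If $a=0$, then the coefficient of $v^{-h}$ in $\beta_n(k)$ is $-kc$. Both cases contradict Lemma \ref{lem:conv}. Thus $L=\tau_g$.

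We now compare $L$ with $\vartheta_g$. Since $L\in\mathcal R$ and $\gamma_g(L)=1$, Proposition \ref{prop:VI} applies. Let $\vartheta'=(S_+^g)^{-1}\vartheta_gS_+^g$.

On $C^-$, every exponent $g+n\ne g$ of $L=S^g_+X^g(S^g_+)^{-1}$ satisfies $\Lambda(g,n)>0$. The same holds for every point of its Newton polytope other than $g$. So it holds for the exponents of $\vartheta_g$ other than $g$, and therefore for those of $\vartheta'$.

Put $T=S_0^gS_-^g$. On $C^+$, every exponent $g+n$ of $S^{-1}LS=T^{-1}X^gT$ satisfies $\Lambda(g,n)\le0$. So the same holds for $S^{-1}\vartheta_gS$, and therefore for $\vartheta'=T(S^{-1}\vartheta_gS)T^{-1}$.

Together these give $\vartheta'=X^g$, that is, $\vartheta_g=\tau_g=L$. For the last assertion, note that $L$ lies in the ring generated by the $F_l$ in our application, and in any case $L_\theta$ is its expansion in the seed $t$ for $\theta\in C_t$, by Proposition \ref{prop:cluster}. This expansion has coefficients in $\N[v^{\pm1}]$ by Proposition \ref{prop:theta}(a).
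\end{proof}

\section{The ring $\mathfrak K_q(\mathfrak g)$}

\subsection{Review of the canonical basis}
We follow the conventions of \cite[Section 2.3]{Ja}. Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\mathfrak g$, with minimal symmetrizer $(d_i)$. The $d_i$ all lie in $\{1,2\}$ or all lie in $\{1,3\}$.

The variables $X_{i,p}$ are indexed by the pairs $(i,p)\in I\times\Z$ in which $p$ has the parity of $i$, for a fixed bipartition of the Dynkin diagram. Their bar-invariant Laurent monomials form a basis of a quantum torus, with $m*m'=q^{\mathcal N(m,m')/2}mm'$ for an integral skew-symmetric form $\mathcal N$. Put
\[
B_{i,s}=X_{i,s-1}X_{i,s+1}\prod_{j:\,c_{ji}<0}X_{j,s}^{c_{ji}}.
\]
The property of $\mathcal N$ which we need is \cite[(2.4)]{Ja}:
\begin{equation}\label{eq:N}
\mathcal N(X_{i,p},B_{j,s}^{-1})=2d_i\,\delta_{ij}(\delta_{s,p+1}-\delta_{s,p-1}).
\end{equation}

The ring $\mathfrak K_q(\mathfrak g)$ is the intersection over $i\in I$ of the subrings generated by the $X_{j,p}^{\pm1}$ with $j\ne i$ and by the binomials $X_{i,p}+X_{i,p}B_{i,p+1}^{-1}$. A monomial is \emph{dominant} if its exponents are nonnegative. We write $m'<m$ if $m'/m$ is a nonempty product of the $B_{i,s}^{-1}$. We use the following results of \cite{JLO}.

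\begin{itemize}
\item[(K1)] For dominant $m$, there is a unique $F_q(m)\in\mathfrak K_q(\mathfrak g)$ whose only dominant monomial is $m$, with coefficient $1$. Every other monomial of $F_q(X_{i,p})$ is $X_{i,p}$ times a product of $B_{j,s}^{-1}$ with $s>p$. (The second statement is immediate from the $q$-algorithm which computes $F_q$.)

\item[(K2)] For dominant $m$, let $E_q(m)$ be the product of the $F_q(X_{i,p})$ over the factors of $m$, ordered by increasing $p$ and then by $i$, and normalized so that $m$ has coefficient $1$. The canonical basis element $L_q(m)$ is the unique bar-invariant element of
\[
E_q(m)+\sum_{m'<m,\ m'\text{ dominant}}q\Z[q]\,E_q(m').
\]
\end{itemize}

Fix integers $p_0<p_1$. Let $M$ be the lattice of monomials in the $X_{i,p}$ with $p_0\le p\le p_1$, written additively. Put $v=q$ and $\Lambda=\mathcal N/2$. Let $J$ be the set of indices $(i,s)$ of the $B_{i,s}$ with $p_0<s<p_1$, and put $b_{(i,s)}=B_{i,s}^{-1}$.

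For $p\le p'$, write $m_i[p,p']=X_{i,p}X_{i,p+2}\cdots X_{i,p'}$. The monomials $m_i[p,p']$ with $p\geq p_0$ and $p'\in\{p_1-1,p_1\}$ form a basis of $M$. By \eqref{eq:N}, they satisfy \eqref{eq:compat} with $d_{(i,s)}=d_i$, the index $(i,s)$ corresponding to $p=s+1$. So we have a seed as in Section \ref{sec:seed}.

Consider the span of the monomials obtained from $M$ by multiplying by products of $B_{i,s}^{-1}$ with $s>p_0$. Let $\pi$ be the truncation which deletes the monomials outside $M$. It is a ring homomorphism, because the deleted monomials are those which involve some $s\ge p_1$, and these span an ideal. It commutes with the bar involution.

The last result that we quote is the cluster structure of \cite[Section 8]{JLO}, which adapts the algorithm of \cite{HL}. We use it for a finite interval, where the mutation sequence is the usual one attached to a word \cite{SW,Qi}.

\begin{itemize}
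\item[(K3)] The quantum $T$-system gives a sequence of mutations of the above seed in which the cluster variables are the elements $\pi F_q(m_i[p,p'])$ with $p_0\le p\le p'\le p_1$. All of these occur, and the last cluster consists of those with $p\in\{p_0,p_0+1\}$.
\end{itemize}

\subsection{Positivity}

\begin{thm}\label{thm:main}
Let $\mathfrak g$ be any complex finite-dimensional simple Lie algebra, and let $L_q(m)$ be a real element of the canonical basis of $\mathfrak K_q(\mathfrak g)$. For every interval $[p_0,p_1]$ containing the second indices of the variables of $m$, we have $\pi L_q(m)=\vartheta_m$. Consequently, all coefficients of $L_q(m)$ lie in $\N[q^{\pm1/2}]$.
\end{thm}

\begin{proof}
The $d_i$ are powers of one prime. By \eqref{eq:N}, the $g$-vector $m_i[p,p']$ of a mutable variable in the last cluster of (K3) pairs to $d_i$ with $b_{(i,p'+1)}$, and to zero with the other $b_j$. So the cone of this cluster is $C^+$, and the seed has a reddening sequence.

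List the cluster variables $\pi F_q(X_{i,p})$, $p_0\le p\le p_1$, in the order used in (K2). Their $g$-vectors $X_{i,p}$ form a basis of $M$. To $X_{i,p}$ attach the subset $\{(j,s)\in J\mid s>p\}$. Condition (a) for a PBW system holds by (K1), and condition (b) holds by \eqref{eq:N}. The two notions of dominance agree, and $E(m')=\pi E_q(m')$ for every dominant $m'\in M$.

Let $m'<m^k$ be dominant. Consider the largest and the smallest $s$ for which some $B_{j,s}^{-1}$ occurs in $m'/m^k$. Dominance forces $m^k$ to contain a variable of level $s+1$ in the first case, and one of level $s-1$ in the second. Thus only indices in $J$ occur. So $m'\in M$, and it has the form $km+n$ with $0\neq n\in N^+$.

By (K2) and Lemma \ref{lem:R}, the element $L=\pi L_q(m)$ is bar-invariant and belongs to $\mathcal R$. Since $L_q(m)$ is real, a comparison of leading coefficients gives $L_q(m)^k=L_q(m^k)$. Applying $\pi$ and (K2), we obtain \eqref{eq:KL} with $g=m$. Theorem \ref{thm:real} now gives $L=\vartheta_m$.

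Finally, $L_q(m)$ has finitely many monomials, so $\pi L_q(m)=L_q(m)$ for large $p_1$. Its coefficients are then nonnegative by Proposition \ref{prop:theta}(a).
\end{proof}

\begin{cor}
In the situation of Theorem \ref{thm:main}, the element $\pi L_q(m)$ has a Laurent expansion with nonnegative coefficients in every seed. Any product of such elements is an $\N[q^{\pm1/2}]$-linear combination of theta functions.
\end{cor}

\begin{proof}
By (K2) and (K3), $\pi L_q(m)$ lies in the quantum cluster algebra. The corollary follows from Theorem \ref{thm:main} and Propositions \ref{prop:theta} and \ref{prop:cluster}.
\end{proof}

\subsection{Comparison}

(a). Each heart subring of $\mathfrak K_q(\mathfrak g)$ is isomorphic to the unipotent quantum coordinate algebra of $\mathfrak g$, and its canonical basis corresponds to the normalized dual canonical basis \cite[Theorem 2.7]{Ja}. So Theorem \ref{thm:main} applies to every element of the dual canonical basis of finite type whose powers all belong to that basis, up to powers of $q$.

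(b). The negative coefficients found in \cite{Ja} occur in the expansions of the $E_q(m)$ in the canonical basis. Theorem \ref{thm:main} concerns expansions in monomials and in theta functions, so there is no conflict.

(c). Our proof uses all powers of a real element, as the definition allows. It does not show that a real element is a cluster monomial, and it makes no assertion about elements which are not real.

\end{document}
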